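\documentclass[11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\fas}{\mathrm{fas}}
\newcommand{\fasw}{\mathrm{fas}_w}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{The optimal constant for minimum weight feedback arc sets\\ in almost all orientations of a graph}
\author{Claude}
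\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be any graph of maximum degree $\Delta$ with nonnegative edge weights of total $w(G)$, and let $D$ be a uniformly random orientation of $G$. We identify the largest constant $\kappa$ such that
\[
\fasw(D)\;\le\;\Bigl(\frac12-\frac{\kappa-o(1)}{\sqrt\Delta}\Bigr)\,w(G)
\]
holds with probability $1-o(1)$ as $\Delta\to\infty$, uniformly in $G$ and its weights. Complete graphs are asymptotically extremal: almost every tournament $T$ on $n$ vertices has
\[
\fas(T)\;=\;\frac12\binom n2-\frac\kappa2\,n^{3/2}+O\bigl(n^{3/2-1/400}\bigr).
\]
This gives the asymptotics of the second term, whose order was found by Spencer. The constant is the limit of explicit finite-dimensional min--max problems and lies between $1.06$ and $1.60$. The proof compares the ordering problem with a non-convex spin glass on $G$ itself. It rests on a concavity theorem for constrained Gaussian free energies and on a decorrelation estimate valid on every graph of large degree.
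\end{abstract}

\section{Introduction}

A \emph{weighted graph} $G=(V,E,w)$ is a finite simple graph with nonnegative edge weights, whose sum is denoted $w(G)$. For an orientation $D$ of $G$, let $\fasw(D)$ be the least weight of a \emph{feedback arc set}, that is, of a set of arcs meeting every directed cycle. We write $\fas(D)$ when all weights are $1$. The \emph{surplus} of an ordering of $V$ is the weight of its forward arcs minus the weight of its backward arcs. If $s(D)$ is the largest surplus, then
\begin{equation}\label{eq:surplus}
\fasw(D)\;=\;\tfrac12\bigl(w(G)-s(D)\bigr).
\end{equation}
Let $w(v)$ and $w_2(v)$ be the $\ell_1$- and $\ell_2$-norms of the weights at a vertex $v$.

Suppose that $G$ has maximum degree $\Delta$. Berger and Shor \cite{BS97}, for unit weights, and Alon \cite{Alo02}, in general, showed that $\fasw(D)\le(\frac12-c/\sqrt\Delta)\,w(G)$ for an absolute constant $c>0$. Zhou \cite{Zho26} proved that every orientation satisfies
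\begin{equation}\label{eq:zhou}
s(D)\;\ge\;\frac{\sqrt2}{6}\sum_{v\in V}w_2(v),
\end{equation}
and deduced that the best constant valid for all $\Delta$ is $c=\sqrt2/6$. The extremal example is the directed triangle, so the behaviour for large $\Delta$ is a separate question.

For large $\Delta$, the classical examples showing that the order $1/\sqrt\Delta$ cannot be improved are random tournaments. Their study began with Erd\H{o}s and Moon \cite{EM65}. Spencer \cite{Spe71,Spe80} proved that the uniformly random tournament $T_n$ has $\fas(T_n)=\frac12\binom n2-\Theta(n^{3/2})$ with high probability, and de la Vega \cite{dlV83} bounded the second term by $1.73\,n^{3/2}$. See \cite{DKR24} for other random oriented graphs and a comparison with experiments. Two questions arise. What is the constant for random tournaments? And can some other graph of the same degree, with suitable weights, have typical orientations that are harder to make acyclic?

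We answer both.

\begin{theorem}\label{thm:main}
There is a constant $\kappa$, given by formula \eqref{eq:kappa} below and satisfying
\[
1.06\;<\;\tfrac23\sqrt{8/\pi}\;\le\;\kappa\;\le\;\sqrt{8/\pi}\;<\;1.60,
\]
for which the following hold.
\begin{itemize}
\item[\textup{(i)}] Let $\varepsilon>0$ and $\Delta\ge\Delta_0(\varepsilon)$. For every weighted graph $G$ of maximum degree at most $\Delta$, a uniformly random orientation $D$ of $G$ satisfies
\[
\fasw(D)\;\le\;\Bigl(\frac12-\frac{\kappa-\varepsilon}{\sqrt\Delta}\Bigr)\,w(G)
\]
with probability at least $1-\varepsilon$.
\item[\textup{(ii)}] With probability tending to $1$,
\[
\fas(T_n)\;=\;\frac12\binom n2-\frac\kappa2\,n^{3/2}+O\bigl(n^{3/2-1/400}\bigr).
\]
In particular, \textup{(i)} fails for every constant larger than $\kappa$.
\end{itemize}
\end{theorem}

In part (i), nothing is assumed about the order, expansion or symmetry of $G$. We have not tried to optimize the exponent in part (ii).

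We treat the surplus as the energy of a spin glass, as Dembo, Montanari and Sen \cite{DMS17} did for cuts in random graphs. For orderings, the covariance of the energy is an indefinite quadratic form, so the Parisi formula \cite{Gue03,Tal06,Pan18} does not apply. Non-convex mean-field models were solved only recently, building on the Hamilton--Jacobi approach of Mourrat \cite{Mou21}. Chen, Issa and Mourrat \cite{CIM26} treated centered Ising spins, and Boursier and Mourrat \cite{BM26} added external fields. For general vector spins, Ho \cite{Ho26} proved convergence of the free energy, and Chen, Ho and Issa \cite{CHI26} identified the limit. Our formula \eqref{eq:kappa} has the Hopf form used in \cite{CIM26,BM26}, and the existence of the limit in (ii) should also be obtainable from \cite{Ho26,CHI26} by discretization. These works concern complete or complete multipartite interaction graphs, whereas (i) requires a theory on arbitrary graphs. We develop one below, without using their results.

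Two facts drive the argument. The first (Theorem~\ref{thm:concave}) is that a Gaussian free energy on any finite set is concave in the covariance, once the law of the sampled point is prescribed. Convexity properties of this type for a single spin are central in \cite{CIM26,BM26}, and fixing the magnetization in order to obtain them is an idea of \cite{BM26}; see also \cite{CHI26} for vector spins. We need the property for the whole interacting system, and derive it from the theory of matrix-valued log-concavity due to Raufi \cite{Rau13} and Cordero-Erausquin \cite{CE19}.

The second fact (Lemma~\ref{lem:decor}) is that, after a small perturbation, the overlaps at the two ends of an edge are uncorrelated on average. It takes over the role usually played by the Ghirlanda--Guerra identities \cite{GG98} and by synchronization \cite{Pan18}. Its proof uses the log-concavity of the disorder conditioned on one sample. Together, the two facts bound the surplus from below by a sum over the edges of $G$, and each summand can be estimated sharply by considering a complete bipartite graph.

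Section~\ref{sec:scheme} defines $\kappa$ and deduces Theorem~\ref{thm:main} from a variational principle, Theorem~\ref{thm:var}. Section~\ref{sec:concave} contains the concavity theorem. Section~\ref{sec:resolution} proves the decorrelation estimate and then Theorem~\ref{thm:var}. Open problems are collected in Section~\ref{sec:conclusion}.

\section{The labelling scheme}\label{sec:scheme}

We take $V=\{1,\dots,n\}$. The letter $C$ denotes an absolute constant that may change from line to line. For vectors and matrices, $\ip\cdot\cdot$ and $|\cdot|$ are the Euclidean inner product and norm, and $\preceq$ is the positive semidefinite order.

We first replace the random directions by independent standard Gaussians $g_{uv}$, $u<v$. Let
\[
s^g(G)\;=\;\max_\tau\sum_{uv\in E,\ u<v}w_{uv}\,g_{uv}\sgn\bigl(\tau(v)-\tau(u)\bigr),
\qquad
\gamma_n\;=\;\frac{\E\,s^g(K_n)}{n\sqrt{n-1}},
\]
where $\tau$ ranges over the permutations of $V$ and $K_n$ has unit weights.

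\begin{lemma}\label{lem:gauss}
\textup{(i)} If $G$ has maximum degree at most $\Delta$ and weights in $[0,1]$, and $D$ is a uniformly random orientation of $G$, then $|\E\,s(D)-\E\,s^g(G)|\le Cn\Delta^{1/3}\log(\Delta+1)$.

\textup{(ii)} We have $\frac23\sqrt{8/\pi}-o(1)\le\gamma_n\le\sqrt{8/\pi}$.
\end{lemma}

\begin{proof}
(i) We use Lindeberg's method, as in \cite{Cha05}. The maximum is effectively over the acyclic orientations of $G$. There are at most $(\Delta+1)^n$ of these, since each is determined by its out-degrees. Replacing the maximum by $b^{-1}\log\sum\exp(b\,\cdot)$ therefore changes it by at most $b^{-1}n\log(\Delta+1)$. The third derivative of the new function in any one $g_{uv}$ is at most $Cb^2$ in absolute value. Hence exchanging the Gaussians for random signs, one at a time, changes its expectation by at most $Cb^2n\Delta$. Take $b=\Delta^{-1/3}$.

(ii) The difference between the sums belonging to $\tau$ and $\tau'$ has variance four times the number of pairs that they order differently. By \cite{DG77}, this number is at most $\sum_v|\tau(v)-\tau'(v)|$. The Sudakov--Fernique inequality thus bounds $\E\,s^g(K_n)$ by $\E\max_\tau2\sum_vB_v(\tau(v)-1)$, where the $B_v$ are independent Brownian motions. This is at most $2n\sqrt{2(n-1)/\pi}$.

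For the lower bound, insert the vertices one at a time, each at its best position. Vertex $i+1$ contributes $\max_{0\le j\le i}(2R_j-R_i)$ for a standard Gaussian random walk $R$. The mean contribution is $(1+o(1))\sqrt{8i/\pi}$, and we sum over $i$.
\end{proof}

Next we define the free energy. Let $\Omega$ be a finite set and let $0\le\zeta_1<\dots<\zeta_k<\zeta_{k+1}=1$. Let $X_1,\dots,X_k$ be independent centered Gaussian vectors in $\R^\Omega$ with covariances $K=(K_1,\dots,K_k)$. For $y\in\R^\Omega$, Parisi's recursion is
\begin{equation}\label{eq:rec}
\varphi_k(y)=\log\sum_{\sigma\in\Omega}e^{y(\sigma)},
\qquad
\varphi_{l-1}(y)=\frac1{\zeta_l}\log\E\,e^{\zeta_l\varphi_l(y+X_l)},
\end{equation}
where the last expression means $\E\,\varphi_l(y+X_l)$ if $\zeta_l=0$. The \emph{constrained free energy} is
\begin{equation}\label{eq:F}
F(K)\;=\;\inf_{\lambda\in\R^\Omega}\Bigl\{\varphi_0(\lambda)-\frac1{|\Omega|}\sum_{\sigma\in\Omega}\lambda(\sigma)\Bigr\}.
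\end{equation}

We approximate orderings by labellings with values in $[d]=\{1,\dots,d\}$, where $d$ is larger than a suitable absolute constant. Except in Section~\ref{sec:concave}, we fix
\[
k=d^4,\qquad \zeta_l=(l-1)/k .
\]
Let $S$ be the $d\times d$ matrix with $S(a,b)=\sgn(b-a)$, and put $\xi(A,B)=\ip A{SBS^\top}$. Since $S^\top=-S$, this bilinear form is symmetric. It satisfies $|\xi(A,B)|\le d^2|A||B|$.

Let $\cQ$ be the cone of sequences $q=(q_1,\dots,q_k)$ of symmetric $d\times d$ matrices with $0=q_0\preceq q_1\preceq\dots\preceq q_k$, and let $\cQ_1=\{p\in\cQ:\tr p_k\le1\}$. For $q\in\cQ$, let $\psi(q)$ be the value of \eqref{eq:F} for $\Omega=[d]$ and $K_l=q_l-q_{l-1}$. For $p,p'\in\cQ_1$ define
\begin{gather*}
\ell_p(q)=\frac{\tr q_k}{2d}-\frac1{2k}\sum_{l=1}^k\ip{p_l}{q_l},
\qquad
\Psi(p)=\sup_{q\in\cQ}\bigl\{\psi(q)-\ell_p(q)\bigr\},\\
I(p,p')=1-\frac1d-\frac1k\sum_{l=1}^k\xi(p_l,p'_l).
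\end{gather*}
Note that $\Psi(p)\ge\psi(0)=\log d>0$ and $I(p,p')\ge-d^2$. We shall prove Theorem~\ref{thm:main} with
\begin{equation}\label{eq:kappa}
\kappa=\lim_{d\to\infty}\kappa_d,
\qquad
\kappa_d=\inf_{p\in\cQ_1}\ \sup_{q\in\cQ}\ \Bigl\{\frac{\psi(q)-\ell_p(q)}d+\frac d4\,I(p,p)\Bigr\},
\end{equation}
and show along the way that $|\kappa-\kappa_d|\le C\sqrt{(\log d)/d}$.

Call a symmetric $n\times n$ matrix $W$ \emph{$\Delta$-flat} if its diagonal is zero, its entries lie in $[0,d^2/\Delta]$, and its row sums are at most $d^2$. An \emph{automorphism} of $W$ is a permutation of $V$ preserving its entries. On $\Omega=[d]^V$ consider the Gaussian process
\[
H(\sigma)\;=\;\sum_{u<v}\sqrt{W_{uv}}\;g_{uv}\,S(\sigma_u,\sigma_v).
\]
Write $F(W)$ for \eqref{eq:F} with $X_1=H$ and $X_2=\dots=X_k=0$, so that $\varphi_0(\lambda)=\E\log\sum_\sigma e^{H(\sigma)+\lambda(\sigma)}$. If $\sigma^*$ is uniformly distributed on $\Omega$, however it depends on the $g_{uv}$, then
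\begin{equation}\label{eq:sandwich}
\E\,H(\sigma^*)\;\le\;F(W)\;\le\;\E\max_\sigma H(\sigma)+n\log d .
\end{equation}
For the first inequality keep only the term $\sigma^*$ of the sum, and for the second take $\lambda=0$. Finally, for $p=(p_v)_{v\in V}\in\cQ_1^V$, put
\[
P_W(p)\;=\;\sum_v\Psi(p_v)+\frac14\sum_{u,v}W_{uv}\,I(p_u,p_v).
\]

\begin{theorem}\label{thm:var}
Let $W$ be $\Delta$-flat with $\Delta\ge d^{160}$.
\begin{itemize}
\item[\textup{(i)}] There is $p\in\cQ_1^V$, invariant under all automorphisms of $W$, with $F(W)\ge P_W(p)-Cn$.
\item[\textup{(ii)}] Suppose that a group of automorphisms of $W$ has either one orbit or two orbits of equal size. Then $F(W)\le P_W(p)+Cn$ for every $p\in\cQ_1^V$ that is constant on these orbits.
\end{itemize}
\end{theorem}

The main terms here have order $dn$, so the errors become negligible as $d$ grows. We postpone the proof and first derive the main result.

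\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $b\in[0,d]$ let $P(b)=\inf_{p\in\cQ_1}\{\Psi(p)+\frac{b^2}4I(p,p)\}$, so that $\kappa_d=P(d)/d$. We shall use that a labelling can be refined to an ordering without loss of surplus: break all ties according to a fixed ordering or according to its reverse, whichever is better.

\medskip\noindent{\bf Step 1: complete graphs.}
Let $n>d^{160}$, and let all off-diagonal entries of $W$ equal $b^2/(n-1)$. Theorem~\ref{thm:var} gives $|F(W)/n-P(b)|\le C$, and \eqref{eq:sandwich} gives $F(W)/n\le b\gamma_n+\log d$.

For the reverse bound, let $\tau$ attain $s^g(K_n)$. By symmetry, $\tau$ is a uniformly random permutation. Independently, let $(n_1,\dots,n_d)$ be multinomial with $n$ trials and equal probabilities. Give label $1$ to the first $n_1$ vertices of $\tau$, label $2$ to the next $n_2$, and so on. The resulting labelling $\sigma^*$ is uniform on $[d]^V$. The surplus lost in passing from $\tau$ to $\sigma^*$ is at most $\sum_as^g(K_n[V_a])$, where $V_1,\dots,V_d$ are the label classes.

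For a fixed partition with these class sizes, the last sum has mean at most $2\sum_an_a^{3/2}\le2(n\sum_an_a^2)^{1/2}$ by Lemma~\ref{lem:gauss}(ii). It is also $(\sum_an_a^2)^{1/2}$-Lipschitz in the $g_{uv}$. There are at most $d^n$ partitions, so by Gaussian concentration its expected maximum over them is at most $C(n\log d\,\sum_an_a^2)^{1/2}$. As $\E\sum_an_a^2\le2n^2/d$, the first inequality of \eqref{eq:sandwich} yields $F(W)/n\ge b\gamma_n-Cb\sqrt{(\log d)/d}$. Altogether,
\begin{equation}\label{eq:Pb}
|P(b)-b\gamma_n|\;\le\;C\sqrt{d\log d}
\qquad\text{for all } b\in[0,d] \text{ and } n>d^{160}.
\end{equation}

Taking $b=d$ shows that $(\gamma_n)$ is a Cauchy sequence. Its limit $\kappa$ satisfies $|\kappa-\kappa_d|\le C\sqrt{(\log d)/d}$, and lies in the stated interval by Lemma~\ref{lem:gauss}(ii). Choosing $d=\lfloor(n-1)^{1/160}\rfloor$ gives $|\gamma_n-\kappa|\le Cn^{-1/400}$. By Lemma~\ref{lem:gauss}(i), $\E\,s(T_n)=\kappa n^{3/2}+O(n^{3/2-1/400})$. Reversing an arc $e$ changes $s(D)$ by at most $2w_e$, so for any weighted graph the Efron--Stein inequality gives
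\begin{equation}\label{eq:ES}
\Var s(D)\;\le\;\sum_{e\in E}w_e^2 .
\end{equation}
Part (ii) now follows from Chebyshev's inequality and \eqref{eq:surplus}.

\medskip\noindent{\bf Step 2: an inequality for one edge.}
Let $m=d^{160}$, and let $W$ be $b^2/m$ times the adjacency matrix of $K_{m,m}$. Its automorphism group is transitive, so Theorem~\ref{thm:var}(i) gives $F(W)\ge2m(P(b)-C)$. Now apply Theorem~\ref{thm:var}(ii) to the subgroup preserving the two sides, with arbitrary values $p,p'\in\cQ_1$ on them. Comparing the two bounds, and letting $n\to\infty$ in \eqref{eq:Pb}, we obtain
\begin{equation}\label{eq:edge}
\Psi(p)+\Psi(p')+\frac{b^2}2\,I(p,p')\;\ge\;2b\kappa-C\sqrt{d\log d}
\qquad(0\le b\le d).
\end{equation}
This step is analogous to the one-species reduction of balanced models in \cite{CIM26}.

\medskip\noindent{\bf Step 3: weights in $[0,1]$.}
Let $G$ have maximum degree at most $\Delta$ and weights in $[0,1]$. Take $d=\lfloor\Delta^{1/160}\rfloor$ and $W_{uv}=d^2w_{uv}^2/\Delta$, with $W_{uv}=0$ on non-edges. Let $p$ be given by Theorem~\ref{thm:var}(i). Since $\Psi\ge0$, we can apply \eqref{eq:edge} to each edge, with $b=dw_{uv}$:
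\[
P_W(p)\;\ge\;\frac1\Delta\sum_{uv\in E}\Bigl(\Psi(p_u)+\Psi(p_v)+\frac{d^2w_{uv}^2}2I(p_u,p_v)\Bigr)
\;\ge\;\frac{2d\kappa\,w(G)}\Delta-Cn\sqrt{d\log d}.
\]
On the other hand, $F(W)\le d\,\Delta^{-1/2}\,\E\,s^g(G)+n\log d$ by \eqref{eq:sandwich}. With Lemma~\ref{lem:gauss}(i), this gives
\begin{equation}\label{eq:bounded}
\E\,s(D)\;\ge\;\frac{2\kappa\,w(G)}{\sqrt\Delta}-Cn\,\Delta^{1/2-1/400}.
\end{equation}

\medskip\noindent{\bf Step 4: arbitrary weights.}
We show that $\E\,s(D)\ge(2\kappa-o(1))\,w(G)/\sqrt\Delta$ uniformly in $G$. Discard the vertices with $w(v)=0$ and normalize $w(G)=\sqrt\Delta$. If $\sum_vw_2(v)\ge14$, then \eqref{eq:zhou} gives $s(D)>2\sqrt{8/\pi}\ge2\kappa$ for every orientation. So assume
\begin{equation}\label{eq:14}
\sum_vw_2(v)\;<\;14 .
\end{equation}

Fix $M\ge2$. At a vertex $v$, at most $\Delta/M$ edges have weight above $Mw(v)/\Delta$. By the Cauchy--Schwarz inequality and \eqref{eq:14}, all such edges together weigh at most $14\sqrt{\Delta/M}$. The edges with weight below $w(v)/(M\Delta)$ at one of their ends $v$ weigh at most $2\sqrt\Delta/M$ in total. Delete the edges of both kinds, but keep the original meaning of $w(v)$. Each remaining edge $uv$ has $|\log w(u)-\log w(v)|\le2\log M$.

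Cut the real line into intervals of length $2M\log M$, and group the vertices according to the interval containing $\log w(v)$. By averaging over shifts of the intervals, we may assume that the remaining edges between different groups weigh at most $\sqrt\Delta/M$. Delete these too. The weight that survives is at least $(1-17/\sqrt M)\sqrt\Delta$.

By Jensen's inequality, deleting edges does not increase $\E\,s(D)$, and the surplus is now additive over the groups. Consider a group $U$ and let $a=\min_{v\in U}w(v)$. Its edges have weight at most $aM^{2M+1}/\Delta$, and $|U|\le\sum_{v\in U}w(v)/a$. We rescale, apply \eqref{eq:bounded} to each group, and sum. Since $\sum_vw(v)=2\sqrt\Delta$, the result is
\[
\E\,s(D)\;\ge\;2\kappa\bigl(1-17/\sqrt M\bigr)-CM^{2M+1}\Delta^{-1/400}.
\]
It remains to let $M\to\infty$ slowly with $\Delta$.

\medskip\noindent{\bf Step 5: high probability.}
Keep the normalization of Step 4. As there, we may assume \eqref{eq:14}. The set $U=\{v:w_2(v)>\Delta^{-1/2}\}$ has at most $14\sqrt\Delta$ elements. Every vertex has at most $|U|$ neighbours in $U$, so the edges meeting $U$ weigh at most $\sqrt{|U|}\sum_vw_2(v)=O(\Delta^{1/4})$. Step 4, applied to $G-U$, gives $\E\,s(D-U)\ge2\kappa-o(1)$, while $\Var s(D-U)\le7\Delta^{-1/2}$ by \eqref{eq:ES}. Moreover $s(D)\ge s(D-U)$, because each deleted vertex can be put back at the better end of the ordering. Chebyshev's inequality and \eqref{eq:surplus} prove (i).
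\end{proof}

\section{Concavity of the constrained free energy}\label{sec:concave}

In this section $\Omega$ and $\zeta_1,\dots,\zeta_k$ are arbitrary. We begin with the standard calculus of the recursion \eqref{eq:rec}. Fix $y\in\R^\Omega$, put $Y_l=y+X_1+\dots+X_l$, and let $\cF_l$ be generated by $X_1,\dots,X_l$. The \emph{tilted law} started at $y$ is defined as follows. Given $\cF_{l-1}$, the vector $X_l$ has density
\[
\exp\bigl(\zeta_l\varphi_l(Y_l)-\zeta_l\varphi_{l-1}(Y_{l-1})\bigr)
\]
with respect to its Gaussian law. Given $\cF_k$, a point $\sigma\in\Omega$ is drawn with probability $e^{Y_k(\sigma)-\varphi_k(Y_k)}$. Let $\mu_l\in\R^\Omega$ be the conditional law of $\sigma$ given $\cF_l$.

\begin{lemma}\label{lem:calculus}
With expectations taken under the tilted law, the following hold.
\begin{itemize}
\item[\textup{(i)}] Each $\varphi_l$ is smooth and convex, its derivatives of every positive order are bounded, and $\varphi_l(y+c\one)=\varphi_l(y)+c$. Moreover,
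\[
\nabla\varphi_l(Y_l)=\mu_l,\qquad
\nabla^2\varphi_l(Y_l)\succeq\zeta_{l+1}\bigl(\diag\mu_l-\mu_l\mu_l^\top\bigr).
\]
\item[\textup{(ii)}] Let $K$ move along a segment with velocity $\dot K$, and put $B_l=\dot K_1+\dots+\dot K_l$. Then the derivative of $\varphi_0(y)$ is
\begin{equation}\label{eq:deriv}
\frac12\,\E\,B_k(\sigma,\sigma)-\frac12\sum_{l=1}^k(\zeta_{l+1}-\zeta_l)\,\E\ip{\mu_l}{B_l\mu_l}.
\end{equation}
\item[\textup{(iii)}] The infimum in \eqref{eq:F} is attained at a point $\lambda$ that is unique up to adding a constant. It is characterized by $\sigma$ being uniform under the tilted law started at $\lambda$. The derivative of $F$ is \eqref{eq:deriv} under that law.
\end{itemize}
\end{lemma}

\begin{proof}
Smoothness, boundedness of the derivatives and the identity for $y+c\one$ pass from $\varphi_l$ to $\varphi_{l-1}$. Differentiating \eqref{eq:rec} once shows that $\nabla\varphi_l(Y_l)$ is a martingale ending at $\mu_k$, so it equals $\mu_l$. Put $M_l=\nabla^2\varphi_l(Y_l)$. Differentiating twice gives
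\begin{equation}\label{eq:hess}
M_{l-1}+\zeta_l\mu_{l-1}\mu_{l-1}^\top=\E\bigl[M_l+\zeta_l\mu_l\mu_l^\top\bigm|\cF_{l-1}\bigr],
\qquad M_k=\diag\mu_k-\mu_k\mu_k^\top .
\end{equation}
The inequality in (i) follows by downward induction, since $\zeta_l\le\zeta_{l+1}$.

By the heat equation, the derivative of $\varphi_0(y)$ is $\frac12\sum_l\ip{\dot K_l}{\E[M_l+\zeta_l\mu_l\mu_l^\top]}$. By \eqref{eq:hess}, the expectation here equals $\E\diag\mu_k-\sum_{j\ge l}(\zeta_{j+1}-\zeta_j)\,\E\mu_j\mu_j^\top$. This proves (ii).

Jensen's inequality gives $\varphi_0(\lambda)\ge\max_\sigma\lambda(\sigma)$, so the function minimized in \eqref{eq:F} is coercive on $\one^\perp$. Its Hessian $M_0\succeq\E M_k$ is positive definite there, and its gradient is $\mu_0-\one/|\Omega|$. Part (iii) follows, the last claim by the envelope theorem.
\end{proof}

\begin{theorem}\label{thm:concave}
The function $F(K_1,\dots,K_k)$ is jointly concave on $k$-tuples of positive semidefinite matrices.
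\end{theorem}

The proof uses the following Brascamp--Lieb inequality for matrix weights.

\begin{lemma}[Cordero-Erausquin \cite{CE19}]\label{lem:BL}
Let $g$ be a $C^2$ map from $\R^m$ to the positive definite $m\times m$ matrices, with $\int|g|<\infty$. For $U=(u_1,\dots,u_m)\in(\R^m)^m$ put
\[
\Theta_g(U)=\sum_{i,j}\Bigl(\ip{g^{-1}(\partial_ig)u_i}{(\partial_jg)u_j}-\ip{(\partial_i\partial_jg)u_i}{u_j}\Bigr).
\]
Suppose that $\Theta_g\ge0$ at every point. Then every $C^1$ map $f\colon\R^m\to\R^m$ with $\int\ip{gf}f<\infty$ satisfies
\[
\min_{h\in\R^m}\int\ip{g(f+h)}{f+h}\;\le\;\int\sup_U\Bigl\{2\sum_i\ip{g\,\partial_if}{u_i}-\Theta_g(U)\Bigr\}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:concave}]
The function $\varphi_0(y)$ is continuous in $K$ and in $\zeta_1$, uniformly in $y$. We may therefore assume that $\zeta_1>0$, and consider a segment $K_l+t\dot K_l$ of positive definite covariances. Regard each $\varphi_l$ as a smooth function of $(y,t)$. The symbols $\nabla$ and $\partial_i$ refer to $y$ only.

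Let $\mathcal L$ be the real linear span of the operators $\partial_t$, $\partial_i$ and $\partial_i\partial_j$. For a function $Z(y,t)$ with $N=\nabla^2Z$ positive definite, define at each point a symmetric bilinear form on $\mathcal L$ by
\[
\Gamma(L,L')=\ip{N^{-1}\nabla LZ}{\nabla L'Z}-LL'Z .
\]
Completing the square, we have for every constant vector $h$
\begin{equation}\label{eq:square}
(L+h\cdot\nabla)^2Z=\ip{N(f+h)}{f+h}-\Gamma(L,L),\qquad\text{where } f=N^{-1}\nabla LZ .
\end{equation}
Call $Z$ \emph{good} if $\Gamma$ is positive semidefinite at every point. Equivalently, $\min_h(L+h\cdot\nabla)^2Z\le0$ at every point, for every $L\in\mathcal L$.

We use this notion only for $Z=e^{\zeta\varphi_l}$ with $0<\zeta\le\zeta_{l+1}$. For these functions, Lemma~\ref{lem:calculus}(i) gives $N\succeq\zeta^2Z\diag\nabla\varphi_l$. The entries of $\nabla\varphi_l(y)$ are at least $ce^{-2|y|}$ for some $c>0$ independent of $y$: this is clear for $l=k$, and is preserved by the recursion because each $\varphi_l$ is Lipschitz. Hence $N$ is positive definite, and $N^{-1}$ and all derivatives of $Z$ grow at most exponentially. All Gaussian integrals below therefore converge.

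The function $Z=e^{\varphi_k}=\sum_ie^{y_i}$ is good. Indeed, $LZ$ is a linear combination of the $e^{y_i}$, so $(L+h\cdot\nabla)Z$ vanishes identically for a suitable $h$. We show that both operations in \eqref{eq:rec} preserve goodness.

\medskip\noindent{\bf Lowering the exponent.}
Let $\varphi=\varphi_l$, and let $\sum_{i,j}A_{ij}\partial_i\partial_j$, with $A$ symmetric, be the second-order part of $L$. Writing $M=\nabla^2\varphi$, we claim that at every point
\begin{equation}\label{eq:power}
\inf_h\,(L+h\cdot\nabla)^2e^{\zeta\varphi}
=\zeta e^{\zeta\varphi}\Bigl(\inf_h\,(L+h\cdot\nabla)^2\varphi+2\zeta\tr(AMAM)\Bigr).
\end{equation}
Since $\one\cdot\nabla e^{\zeta\varphi}=\zeta e^{\zeta\varphi}$, the left side is unchanged if we minimize over all operators $L+h\cdot\nabla+c$ with $c\in\R$. Conjugation by the exponential of an affine function of $(y,t)$ permutes this family of operators. After taking out the factor $e^{\zeta\varphi}$, we may thus replace $\varphi$ by $\chi$, the difference between $\varphi$ and its first-order Taylor polynomial in $(y,t)$ at the given point. Up to terms of order six, $e^{\zeta\chi}=1+\zeta\chi+\frac12\zeta^2\chi^2$. With $L'=L+h\cdot\nabla$, we get at that point
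\[
(L'+c)^2e^{\zeta\chi}=\bigl(c+\zeta\tr(AM)\bigr)^2+\zeta\,(L')^2\varphi+2\zeta^2\tr(AMAM).
\]
Minimizing over $c$ and $h$ proves \eqref{eq:power}. Now $\tr(AMAM)=|M^{1/2}AM^{1/2}|^2\ge0$. Hence if $e^{\zeta_{l+1}\varphi_l}$ is good, then so is $e^{\zeta_l\varphi_l}$.

\medskip\noindent{\bf Gaussian convolution.}
Suppose that $Z=e^{\zeta_l\varphi_l}$ is good, and let $\widetilde Z=e^{\zeta_l\varphi_{l-1}}$. Fix $(y,t)$, and let $\rho$ be the Gaussian density with mean $y$ and covariance $K_l+t\dot K_l$. Given $\widetilde L\in\mathcal L$, form $L\in\mathcal L$ by replacing $\partial_t$ with $\partial_t+\frac12\sum_{i,j}\dot K_l(i,j)\partial_i\partial_j$. The heat equation gives
\begin{equation}\label{eq:heat}
(\widetilde L+h\cdot\nabla)^2\widetilde Z\,(y,t)=\int\rho\,(L+h\cdot\nabla)^2Z .
\end{equation}

We apply Lemma~\ref{lem:BL} with $g=\rho N$ and $f=N^{-1}\nabla LZ$. For $U=(u_i)$ let $L_U=\sum_i(u_i\cdot\nabla)\partial_i\in\mathcal L$. Because $N$ is a Hessian, $\sum_i(\partial_iN)u_i=\nabla L_UZ$, and so $\Theta_N(U)=\Gamma(L_U,L_U)$. The product rule and the log-concavity of $\rho$ give
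\[
\Theta_g(U)=\rho\,\Theta_N(U)-\rho\sum_{i,j}(\partial_i\partial_j\log\rho)\ip{Nu_i}{u_j}\;\ge\;\rho\,\Gamma(L_U,L_U)\;\ge\;0 .
\]
Differentiating $Nf=\nabla LZ$, we also find
\[
\sum_i\ip{N\partial_if}{u_i}=L_ULZ-\ip f{\nabla L_UZ}=-\Gamma(L,L_U).
\]
The supremum in Lemma~\ref{lem:BL} is therefore at most
\[
\rho\,\sup_U\bigl\{-2\Gamma(L,L_U)-\Gamma(L_U,L_U)\bigr\}\;\le\;\rho\,\Gamma(L,L),
\]
as $\Gamma(L+L_U,L+L_U)\ge0$. So some $h$ satisfies $\int\rho\ip{N(f+h)}{f+h}\le\int\rho\,\Gamma(L,L)$. By \eqref{eq:square}, the right side of \eqref{eq:heat} is at most $0$ for this $h$. Thus $\widetilde Z$ is good.

\medskip
By induction, $e^{\zeta_1\varphi_0}$ is good. Then \eqref{eq:power} with $L=\partial_t$ gives $\inf_h(\partial_t+h\cdot\nabla)^2\varphi_0\le0$ at every point. The minimizer $\lambda(t)\in\one^\perp$ of \eqref{eq:F} is smooth in $t$, by the implicit function theorem. Differentiating the minimum twice, we conclude that
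\[
\frac{d^2}{dt^2}F(K+t\dot K)=\min_h\,(\partial_t+h\cdot\nabla)^2\varphi_0\,(\lambda(t),t)\;\le\;0 .\qedhere
\]
\end{proof}

\begin{remark}
If the covariances are invariant under a group acting transitively on $\Omega$, then $\lambda=0$ is the minimizer. By scaling, Theorem~\ref{thm:concave} then implies that the expected maximum of a centered Gaussian process invariant under that group is a concave function of its covariance.
\end{remark}

\section{Resolution of the variational problem}\label{sec:resolution}

We return to $\Omega=[d]^V$, $k=d^4$ and $\zeta_l=(l-1)/k$. Fix a $\Delta$-flat matrix $W$ with $\Delta\ge d^{160}$, and put $\delta=d^{-8}$. Encode a labelling by $x(\sigma)=(e_{\sigma_v})_{v\in V}\in(\R^d)^V$, where $e_1,\dots,e_d$ is the standard basis.

Given $t\in[0,1]$ and $q=(q_v)\in\cQ^V$, let $z_1,\dots,z_k\in(\R^d)^V$ be centered Gaussian vectors, independent of each other and of $H$. The covariance $A_l$ of $z_l$ is block diagonal, with blocks $q_{v,l}-q_{v,l-1}$. Write $F(t,q)$ for the constrained free energy of
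\[
X_1(\sigma)=\sqrt t\,H(\sigma)+\ip{z_1}{x(\sigma)},\qquad X_l(\sigma)=\ip{z_l}{x(\sigma)}\quad(2\le l\le k).
\]
These covariances are linear in $(t,q)$, so $F(t,q)$ is concave by Theorem~\ref{thm:concave}. Moreover,
\begin{equation}\label{eq:ends}
F(t,0)=F(tW),\qquad F(0,q)=\sum_v\psi(q_v).
\end{equation}
For the second identity, take $\lambda(\sigma)=\sum_v\lambda_v(\sigma_v)$, where $\lambda_v$ is the minimizer defining $\psi(q_v)$. The recursion then splits over the vertices and $\sigma$ is uniform, so $\lambda$ is optimal by Lemma~\ref{lem:calculus}(iii).

From now on we work under the tilted law started at the minimizer $\lambda$, viewed as a law of the $g_{uv}$, the $z_l$ and $\sigma$. \emph{Under this law the labels $\sigma_v$ are independent and uniform.} Given all these variables, draw $\sigma^l$ from $\mu_l$. Then $\sigma$ and $\sigma^l$ are conditionally independent with law $\mu_l$, given $\cF_l$. Put
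\[
m_l=\E[x(\sigma)\mid\cF_l],\qquad r_{v,l}=e_{\sigma_v}e_{\sigma^l_v}^\top,\qquad
\hat p_{v,l}=\E\,r_{v,l}=\E\,m_{v,l}m_{v,l}^\top,
\]
where $m_{v,l}\in\R^d$ is the block of $m_l$ at $v$. Since $(m_{v,l})_l$ is a martingale of probability vectors, $\hat p_v\in\cQ_1$. Since $\lambda$ is unique up to constants, $\hat p$ is invariant under every automorphism of $W$ that preserves $q$.

The covariance of $H$, evaluated at the pair $(\sigma,\sigma^l)$, is $\frac12\sum_{u,v}W_{uv}\,\xi(r_{u,l},r_{v,l})$. Also $\E\,S(\sigma_u,\sigma_v)^2=1-1/d$ for $u\ne v$. Formula \eqref{eq:deriv} therefore gives
\begin{align}
\partial_tF(t,q)&=\frac14\sum_{u,v}W_{uv}\Bigl(1-\frac1d-\frac1k\sum_l\E\,\xi(r_{u,l},r_{v,l})\Bigr),\label{eq:dt}\\
\partial_qF(t,q)[\dot q]&=\sum_v\ell_{\hat p_v}(\dot q_v).\label{eq:dq}
\end{align}
In particular $|\partial_tF|\le nd^2$, as $|\xi(r_{u,l},r_{v,l})|\le1$. The next lemma allows us to move the expectation in \eqref{eq:dt} inside $\xi$.

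\begin{lemma}\label{lem:decor}
Suppose that $A_l\succeq\delta\,\mathrm{Id}$ for all $l$ and $\tr q_{v,k}\le d^{18}$ for all $v$. Then
\[
\Bigl|\partial_tF(t,q)-\frac14\sum_{u,v}W_{uv}\,I(\hat p_u,\hat p_v)\Bigr|\;\le\;Cn .
\]
\end{lemma}

\begin{proof}
As in the mean-field approximation of \cite{BM17}, we use that $W$ has few large eigenvalues. Its operator norm is at most $d^2$ and $\tr W^2\le nd^4/\Delta$. Hence at most $n\Delta^{-1/2}$ eigenvalues exceed $d^2\Delta^{-1/4}$ in absolute value. Let $\Pi$ be the orthogonal projection onto the corresponding eigenvectors, acting on $\R^V\otimes\R^{d\times d}$. Its rank $R$ satisfies $R\le d^2n\Delta^{-1/2}$, so
\[
\sqrt{Rn}\;\le\;nd^{-39}.
\]
For $a=(a_v)$ in this space, $|\sum_{u,v}W_{uv}\,\xi(a_u,a_v)|\le d^4(|\Pi a|^2+\Delta^{-1/4}|a|^2)$. We take $a=r_l-\E r_l$, where $r_l=(r_{v,l})_v$. As $|r_l|^2=n$, it suffices by \eqref{eq:dt} to prove
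\begin{equation}\label{eq:goal}
\frac1k\sum_{l=1}^k\E\,|\Pi(r_l-\E r_l)|^2\;\le\;\frac{Cn}k .
\end{equation}
We may assume $R\ge1$. We bound separately the fluctuations of $\Pi r_l$ given $\sigma$ and those of its conditional mean.

\medskip\noindent{\bf The law of the disorder given $\sigma$.}
Let $\omega$ be the vector consisting of the $g_{uv}$ and the $A_l^{-1/2}z_l$. Multiplying the densities in the definition of the tilted law, we see that given $\sigma$ the density of $\omega$ is proportional to $e^{-\mathcal U}$, where
\begin{equation}\label{eq:potential}
\mathcal U=\frac12|\omega|^2-Y_k(\sigma)+\frac1k\sum_{l=1}^k\varphi_l(Y_l).
\end{equation}
Each $Y_l$ is affine in $\omega$ and each $\varphi_l$ is convex, so $\nabla^2\mathcal U\succeq\mathrm{Id}$. By the Brascamp--Lieb inequality \cite{BL76}, any such density has covariance matrix at most $\mathrm{Id}$.

Now take as coordinates the $g_{uv}$ and the partial sums $y_l=z_1+\dots+z_l$. Both $Y_l$ and $m_l$ depend only on $(g,y_l)$, and
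\begin{equation}\label{eq:score}
\nabla_{y_l}\mathcal U=\eta_l+\frac{m_l}k,
\qquad
\eta_l=\begin{cases}A_l^{-1}z_l-A_{l+1}^{-1}z_{l+1},&l<k,\\ A_k^{-1}z_k-x(\sigma),&l=k.\end{cases}
\end{equation}
The linear part of the map $\omega\mapsto\eta_l$ has operator norm at most $\sqrt{2/\delta}$. Therefore $\Cov(\eta_l\mid\sigma)\preceq(2/\delta)\,\mathrm{Id}$.

\medskip\noindent{\bf Fluctuations given $\sigma$.}
A subscript $\sigma$ will denote conditioning on $\sigma$. Let $\bar r_l=(e_{\sigma_v}m_{v,l}^\top)_v$ be the average of $r_l$ over $\sigma^l$. Let $b=(b_v)$ run through an orthonormal basis of the range of $\Pi$. For each $b$ put $h=(b_v^\top e_{\sigma_v})_v$. Then $|h|\le1$ and
\[
\ip b{r_l}=\ip h{x(\sigma^l)},\qquad a_l:=\ip b{\bar r_l}=\ip h{m_l}.
\]
Integration by parts in $y_l$ along the direction $h$ gives, by \eqref{eq:score},
\begin{equation}\label{eq:ibp}
k\,\E_\sigma\bigl[h\cdot\nabla_{y_l}a_j\bigr]=\Cov_\sigma(a_j,a_l)+k\Cov_\sigma\bigl(a_j,\ip h{\eta_l}\bigr).
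\end{equation}
We have $\sum_b\Var_\sigma a_j\le\E_\sigma|\bar r_j|^2\le n$. By the Cauchy--Schwarz inequality, the last term of \eqref{eq:ibp}, summed over $b$, is in absolute value at most
\[
\theta:=k\sqrt{2Rn/\delta}\;\le\;n/k .
\]

We use \eqref{eq:ibp} twice. For $j=l+1$ its left side vanishes, so $a_l$ and $a_{l+1}$ are nearly uncorrelated. With $\nu_l=\sum_b\Var_\sigma a_l$, this gives
\[
\nu_l+\nu_{l+1}\;\le\;\sum_b\Var_\sigma(a_{l+1}-a_l)+2\theta\;\le\;\E_\sigma|m_{l+1}-m_l|^2+2\theta .
\]
Average over $\sigma$ and sum over $l<k$. Since $(m_l)$ is a martingale with $|m_k|^2\le n$, we obtain $\sum_l\E\nu_l\le n+2k\theta\le3n$.

For $j=l$, the quantity $h\cdot\nabla_{y_l}a_l$ is the second derivative of $\varphi_l(Y_l)$ along $h$. By Lemma~\ref{lem:calculus}(i) and $\zeta_{l+1}\ge1/k$, it is at least $1/k$ times the variance of $\ip h{x(\sigma^l)}$ over the choice of $\sigma^l$. So \eqref{eq:ibp} gives $\E_\sigma|\Pi(r_l-\bar r_l)|^2\le\nu_l+\theta$. Adding the two contributions to the conditional variance, we get
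\begin{equation}\label{eq:within}
\frac1k\sum_l\E\,|\Pi(r_l-\E_\sigma r_l)|^2\;\le\;\frac1k\sum_l(2\,\E\nu_l+\theta)\;\le\;\frac{7n}k .
\end{equation}

\medskip\noindent{\bf Fluctuations of the conditional mean.}
In \eqref{eq:potential}, only the affine term $Y_k(\sigma)=\lambda(\sigma)+\ip{c(\sigma)}\omega$ depends on $\sigma$. For any coefficient vector $c$, the Jacobian of the mean of $\omega$ with respect to $c$ is the covariance of $\omega$, which is at most $\mathrm{Id}$. Writing $\dist$ for the Hamming distance, we deduce that
\[
|\E_\sigma\omega-\E_{\sigma'}\omega|^2\;\le\;|c(\sigma)-c(\sigma')|^2\;\le\;(4d^2+2d^{18})\dist(\sigma,\sigma').
\]
The last step uses the bounds on the row sums of $W$ and on $\tr q_{v,k}$. The vector $\nabla_{y_l}\mathcal U$ has conditional mean zero, so $\E_\sigma m_l=-k\,\E_\sigma\eta_l$ by \eqref{eq:score}. Since $\E_\sigma r_{v,l}=e_{\sigma_v}(\E_\sigma m_{v,l})^\top$ and $|m_{v,l}|\le1$, the map $f(\sigma)=\Pi\,\E_\sigma r_l$ satisfies
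\[
|f(\sigma)-f(\sigma')|^2\;\le\;\Lambda\dist(\sigma,\sigma'),\qquad \Lambda=Ck^2\delta^{-1}d^{18}=Cd^{34}.
\]

Now recall that $\sigma$ has independent coordinates. By the bounded differences inequality, two subsets of $\Omega$ at Hamming distance $s$ have probabilities whose product is at most $e^{-s^2/n}$. Hence, for a unit vector $b$, the variable $\ip b{f(\sigma)}$ exceeds its median by $u$ or more with probability at most $2\exp(-u^4/(\Lambda^2n))$, and likewise from below. The unit sphere of the range of $\Pi$ has a $\frac12$-net of size at most $5^R$. So, for an independent copy $\sigma'$ of $\sigma$,
\[
\Prob\bigl(|f(\sigma)-f(\sigma')|>4u\bigr)\;\le\;4\cdot5^R\exp\bigl(-u^4/(\Lambda^2n)\bigr).
\]
Integrating this tail bound gives $\E|f-\E f|^2\le C\Lambda\sqrt{Rn}\le Cnd^{-5}$. Together with \eqref{eq:within}, this proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
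Define $q^\circ\in\cQ^V$ by $q^\circ_{v,l}=l\delta\,\mathrm{Id}$. For every $p\in\cQ_1$ we have $0\le\ell_p(q_v^\circ)\le k\delta/2\le1$. So \eqref{eq:ends} and \eqref{eq:dq} give
\begin{equation}\label{eq:small}
F(tW)\;\le\;F(t,q^\circ)\;\le\;F(tW)+n .
\end{equation}

(i) Let $p=\hat p$, computed at $(1,q^\circ)$. It is invariant under all automorphisms of $W$. By concavity, \eqref{eq:ends} and \eqref{eq:dq}, every $q\in\cQ^V$ satisfies
\[
\sum_v\psi(q_v)=F(0,q)\;\le\;F(1,q^\circ)-\partial_tF(1,q^\circ)+\sum_v\bigl(\ell_{p_v}(q_v)-\ell_{p_v}(q^\circ_v)\bigr).
\]
Move the terms $\ell_{p_v}(q_v)$ to the left, take the supremum over $q$, and use \eqref{eq:small}. This gives $\sum_v\Psi(p_v)+\partial_tF(1,q^\circ)\le F(W)+n$. By Lemma~\ref{lem:decor}, $P_W(p)\le F(W)+Cn$.

\medskip
(ii) We first note that every $q\in\cQ$ satisfies
\begin{equation}\label{eq:coercive}
\psi(q)-\ell_0(q)\;\le\;2\log d-\frac{\tr q_k}{2dk}.
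\end{equation}
Indeed, raising every $\zeta_l$ to $\zeta=1-1/k$ can only increase $\varphi_0$. Since $(\sum_ax_a)^\zeta\le\sum_ax_a^\zeta$ for $x_a\ge0$, it follows that $\varphi_0(\lambda)\le\zeta^{-1}\log\sum_a\exp(\zeta\lambda(a)+\zeta^2q_k(a,a)/2)$. The choice $\lambda(a)=-\zeta q_k(a,a)/2$ gives \eqref{eq:coercive}.

In particular $\Psi(0)\le2\log d$. Replacing $p$ by $0$ if that lowers $P_W$, we may assume $P_W(p)\le P_W(0)\le Cnd^2$. As $I\ge-d^2$, this implies $\sum_v\Psi(p_v)\le Cnd^4$. Put $\tilde p=(1-\delta)p$, and define
\[
\Phi(t,q)=F(t,q)-\sum_v\ell_{\tilde p_v}(q_v),\qquad \Phi^*(t)=\sup_q\Phi(t,q),
\]
where $q$ ranges over the elements of $q^\circ+\cQ^V$ that are constant on the orbits. We have $\ell_{\tilde p_v}=(1-\delta)\ell_{p_v}+\delta\ell_0$, so \eqref{eq:ends} and \eqref{eq:coercive} give
\begin{equation}\label{eq:start}
\Phi(0,q)\;\le\;\sum_v\Psi(p_v)+n-\frac\delta{2dk}\sum_v\tr q_{v,k}.
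\end{equation}
Also $\Phi(t,q)\le\Phi(0,q)+nd^2$, while $\Phi(t,q^\circ)\ge F(tW)-n\ge-n$ by \eqref{eq:small} and \eqref{eq:sandwich}. Hence the supremum is attained, at some $q$ with $\sum_v\tr q_{v,k}\le Cnd^{17}$. Each orbit contains at least half of the vertices, so $\tr q_{v,k}\le d^{18}$ for all $v$. Thus Lemma~\ref{lem:decor} applies at $(t,q)$.

Compute $\hat p$ at this maximizer, and let $\dot q_{v,l}=\sum_uW_{uv}\,S(\hat p_{u,l}+\tilde p_{u,l})S^\top$. Then $\dot q$ lies in $\cQ^V$ and is constant on the orbits, so the derivative of $\Phi(t,\cdot)$ in this direction is at most $0$. By \eqref{eq:dq} and the symmetry of $W$ and $\xi$, this says
\[
0\;\le\;\sum_{v,l}\ip{\hat p_{v,l}-\tilde p_{v,l}}{\dot q_{v,l}}
=\sum_{u,v,l}W_{uv}\bigl(\xi(\hat p_{u,l},\hat p_{v,l})-\xi(\tilde p_{u,l},\tilde p_{v,l})\bigr).
\]
Since $I(\tilde p_u,\tilde p_v)\le I(p_u,p_v)+2\delta d^2$, Lemma~\ref{lem:decor} now gives
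\[
\partial_tF(t,q)\;\le\;\frac14\sum_{u,v}W_{uv}\,I(p_u,p_v)+Cn .
\]
The function $\Phi^*$ is Lipschitz. Wherever it is differentiable in $(0,1)$, its derivative equals $\partial_tF(t,q)$ at a maximizer $q$. Integrating over $t$ and using \eqref{eq:start}, we conclude that
\[
F(W)-n\;\le\;\Phi^*(1)\;\le\;\Phi^*(0)+\frac14\sum_{u,v}W_{uv}\,I(p_u,p_v)+Cn\;\le\;P_W(p)+Cn .\qedhere
\]
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Theorem~\ref{thm:main} gives the asymptotically optimal constant in Alon's inequality when the graph and the weights are arbitrary and the orientation is typical. This constant is more than four times the value $\sqrt2/6$ that is optimal over all degrees and all orientations.

We have not determined the constant for the \emph{worst} orientation as $\Delta\to\infty$. Let $c(\Delta)$ be the infimum of $\sqrt\Delta\,(\frac12-\fasw(D)/w(G))$ over all orientations $D$ of all weighted graphs $G$ with maximum degree at most $\Delta$ and $w(G)>0$. Part (ii) gives $\limsup_{\Delta\to\infty}c(\Delta)\le\kappa$. We do not know whether $c(\Delta)$ converges, and the same question remains for the tournaments that are extremal in the problem of Erd\H{o}s and Moon. Our proof uses the independence of the directions from its first step.

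Two further problems concern $\kappa$ itself. The first is to evaluate \eqref{eq:kappa} numerically with good precision. The second is algorithmic. Greedy insertion, as in the proof of Lemma~\ref{lem:gauss}(ii), achieves the constant $\frac23\sqrt{8/\pi}$ on complete graphs, but our proof of Theorem~\ref{thm:main} does not construct an ordering. Can an ordering of $T_n$ with surplus $(\kappa-\varepsilon)n^{3/2}$ be found in polynomial time, for every fixed $\varepsilon>0$?

\end{document}
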